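# The Faber–Krahn problem for the MIT bag model beyond the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether the ball minimizes the first positive eigenvalue of the generalized MIT bag Dirac operator at fixed volume. In every dimension $n\ge4$ it does not, and the volume gives no lower bound beyond the trivial one. In dimension three we prove the Faber–Krahn inequality for all smooth convex domains once the mass or the boundary parameter exceeds a universal threshold. We also prove it for all parameters on domains $C^1$-close to a ball. This local statement is false for $n\ge4$.

## 1. Introduction

Let $n\ge2$ and $N=2^{\lfloor (n-1)/2\rfloor}$. Let $\sigma_j$ be $n$ matrices of size $N\times N$ with $\sigma_j^*\sigma_k+\sigma_k^*\sigma_j=2\delta_{jk}$; for $n=3$ take the Pauli matrices. Put $\sigma(x)=\sum x_j\sigma_j$, $D=\sum\sigma_j\partial_j$ and $D^\dagger=\sum\sigma_j^*\partial_j$. All domains are bounded and smooth, $\nu$ is the outer normal, and $B$ is the unit ball.

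For $m\ge0$ and $b>0$, the generalized MIT bag operator is
$$H(u,v)=(mu-iD^\dagger v,\ -iDu-mv),\qquad u,v\in H^1(\Omega;\mathbb C^N),\quad v=ib\,\sigma(\nu)u\ \text{ on }\partial\Omega .$$
The case $b=1$ is the MIT bag, or infinite mass, condition. For $n=3$ these are the operators $A_\vartheta$ of Behrndt, Holzmann and Mas [BHM], with $b=(\vartheta-1)/(\vartheta+1)$. In every dimension $H$ is self-adjoint with compact resolvent (see [BHM] and [DP, §4.1]). Let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be its eigenvalues in $(m,\infty)$.

The Faber–Krahn problem asks whether balls minimize $\lambda_1$ at fixed volume. The best previous results known to me are the following.

* For $n=2$ and $b=1$, the inequality was conjectured in [ABLO], after the bound $\lambda_1^2\ge2\pi/|\Omega|$ of [BFSV]. Ammari and Qiu [AQ] recently proved it for simply connected domains.
* For $n=3$, the problem is the main motivation of Arrizabalaga, Mas, Sanz-Perela and Vega [AMSV]. They prove the inequality for each fixed $\Omega$ when $b\ge b_0(\Omega)$. Behrndt, Frymark, Holzmann and Stelzer-Landauer [BFHS] prove it for each fixed $\Omega$ close enough to the nonrelativistic limit. Both thresholds depend on $\Omega$, so neither result identifies a minimizer, even a local one, for given parameters.

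For a function $\eta$ on the unit sphere write $\Omega_\eta=\{r\omega:0\le r<1+\eta(\omega)\}$.

**Theorem A (failure for $n\ge4$).** Let $m\ge0$, $b>0$, $j\in\mathbb N$ and $\varepsilon>0$.

1. If $n=4$, every domain $\Omega$ can be deformed, by a diffeomorphism moving points less than $\varepsilon$, into a domain $\Omega'$ of the same volume with $\lambda_j(\Omega')<m+\varepsilon$.
2. If $n\ge4$, the infimum of $\lambda_j$ over domains of any prescribed volume that are diffeomorphic to a ball equals $m$.
3. If $n\ge4$, there is a smooth $\eta$ with $\|\eta\|_{C^1}<\varepsilon$, $|\Omega_\eta|=|B|$ and $\lambda_1(\Omega_\eta)<\lambda_1(B)$.

**Theorem B (local minimality for $n=3$).** For all $m\ge0$ and $b>0$ there are $\delta_0,c>0$ with the following property. If $\|\eta\|_{C^1(S^2)}\le\delta_0$, $|\Omega_\eta|=|B|$ and $\Omega_\eta$ has barycentre $0$, then
$$\lambda_1(\Omega_\eta)\ge\lambda_1(B)+c\,\|\eta\|_{H^{1/2}(S^2)}^2 .$$

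**Theorem C (convex domains for $n=3$).** There is an absolute constant $M$ with the following property. If $b(1+mR)\ge M$, then every convex domain $\Omega\subset\mathbb R^3$ with $|\Omega|=|B_R|$ satisfies $\lambda_1(\Omega)\ge\lambda_1(B_R)$, with equality only for balls.

I do not settle the three-dimensional problem for arbitrary domains and parameters.

Theorem A rests on a chiral corrugation of a flat boundary in $\mathbb R^4$ that lowers the boundary energy by a fixed factor. We repeat it at finer and finer scales, an idea borrowed from Wolff's counterexamples for harmonic gradients [W]. In $\mathbb R^3$ there are conserved currents that prevent this, and they drive the proofs of Theorems B and C. The general scheme of expanding around the ball in spherical harmonics goes back to Fuglede [F].

## 2. Preliminaries

For $a>0$ let
$$q_a(u)=\int_\Omega|Du|^2+a\int_{\partial\Omega}|u|^2 .$$
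As distributions on $\mathbb R^n$,
$$D(1_\Omega u)=1_\Omega Du-\sigma(\nu)u\,dS. \tag{1}$$
This shows that $q_a$ is closable and that its closure has trivial kernel. By the trace theorem, $q_a(u)^{1/2}$ bounds the right side of (1) in $H^{-3/4}(\mathbb R^n)$. So the form norm bounds $1_\Omega u$ in $H^{1/4}(\mathbb R^n)$, and $q_a$ has discrete eigenvalues $0<\mu_1(\Omega,a)\le\mu_2(\Omega,a)\le\dots$.

The following reduction is of a known type; compare [ABLO].

**Lemma 1.** For $\lambda>m$, the numbers $\lambda_j(\Omega)-\lambda$ and $\mu_j(\Omega,b(\lambda+m))-(\lambda^2-m^2)$ have the same sign.

*Proof.* By Green's formula and $H=H^*$, the pair $(u,v)$ lies in $\ker(H-\lambda)$ exactly when $v=-iDu/(\lambda+m)$ and $u$ lies in the eigenspace of $q_{b(\lambda+m)}$ for $\lambda^2-m^2$.

By min-max, $\mu_j(\Omega,a)/a$ is positive, continuous and nonincreasing in $a$. Hence
$$\lambda\mapsto\frac{\mu_j(\Omega,b(\lambda+m))}{\lambda+m}-(\lambda-m)$$
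is strictly decreasing and has exactly one zero in $(m,\infty)$. These zeros are the $\lambda_j$, with multiplicity. ∎

Green's formula also gives, for any eigenfunction,
$$b\int_{\partial\Omega}|u|^2=(\lambda-m)\|u\|_2^2-(\lambda+m)\|v\|_2^2. \tag{2}$$
In particular $m$ is not an eigenvalue, since $u$ and $v$ would be harmonic with zero trace.

Define the spherical Dirac operator $\mathcal L$ by $\sigma(x)^*D=r\partial_r-\mathcal L$. It is symmetric on the sphere and satisfies $\mathcal L(\mathcal L+n-2)=-\Delta_{S^{n-1}}$. Thus $\mathcal L\le\ell$ on spherical harmonics of degree $\ell$.

Let $j_{\alpha,i}$ be the positive zeros of the Bessel function $J_\alpha$. For $0<k<j_{n/2-1,1}$ put
$$a_\ell(k)=\frac{kJ_{\ell+n/2}(k)}{J_{\ell+n/2-1}(k)}=\sum_{i}\frac{2k^2}{j_{\ell+n/2-1,i}^2-k^2}.$$
This is positive, strictly increasing in $k$ and strictly decreasing in $\ell$.

**Lemma 2.** Let $a_0(k)=a$. Then $\mu_1(B,a)=k^2$. The eigenfunctions are $f\xi$ with $\xi\in\mathbb C^N$, where $f$ is the entire radial solution of $-\Delta f=k^2f$ with $f(1)=1$.

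*Proof.* The eigenvalue problem is $-\Delta u=k'^2u$ with $(a+\partial_r-\mathcal L)u=0$ on the sphere. Let $0<k'\le k$. On solutions of degree $\ell$, the boundary operator acts as
$$a+\ell-a_\ell(k')-\mathcal L\ \ge\ a-a_\ell(k').$$
This is strictly positive unless $\ell=0$ and $k'=k$. In that case the operator vanishes. ∎

## 3. A periodic boundary that costs less than a flat one

Let $\mathbb H$ be the quaternions, with units $e_0=1,e_1,e_2,e_3$ and the Euclidean inner product. We identify $\mathbb R^3$ with $\operatorname{Im}\mathbb H$. Put $\mathsf D=\sum_{j=1}^3e_j\partial_j$, so that
$$\mathsf D(g_0+\vec g)=-\operatorname{div}\vec g+\nabla g_0+\operatorname{curl}\vec g,\qquad \mathsf D^2=-\Delta_{\mathbb R^3}.$$
In this section points are $(x_0,x')\in\mathbb R\times\mathbb T^3$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $\nabla$ acts in $x'$. Square brackets denote the mean over $\mathbb T^3$.

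**Proposition 3.** For every small $t>0$ there are a smooth function $\eta_t$ on $\mathbb T^3$ with $\|\eta_t\|_{C^1}=O(t)$, and an $\mathbb H$-valued solution $w$ of $(\partial_0+\mathsf D)w=0$, such that
$$\gamma:=\Big[\,|w(\eta_t(x'),x')|^2\sqrt{1+|\nabla\eta_t|^2}\,\Big]<1,\qquad |w-1|\le Ce^{x_0}\ \text{ for }x_0\le1 .$$

*Proof.* Let $\Lambda=(-\Delta_{\mathbb T^3})^{1/2}$. We extend every trigonometric polynomial $g$ of mean zero harmonically, as $e^{x_0\Lambda}g$. Let $\varphi$ be a real one, to be chosen later. On $\mathbb T^3$ define
$$F=\tfrac12(\Lambda\varphi)\nabla\varphi,\qquad \rho=\Lambda^{-1}\operatorname{div}F,\qquad K=\Lambda^{-1}\operatorname{curl}F,\qquad \mathcal H=[F\cdot K].$$
Here $[F]=0$ because $\Lambda\partial_j$ is antisymmetric. Extend $F,\rho,K$ harmonically. With $Q=\Lambda\varphi-\nabla\varphi$, set
$$w=1+\tfrac t2Q+\tfrac{t^2}2(\rho+F-K),\qquad v=1+\tfrac t2\bar Q+\tfrac{t^2}2(\rho-F-K).$$
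We have $\rho+F-K=(1-\Lambda^{-1}\mathsf D)F$ and $\rho-F-K=-(1+\Lambda^{-1}\mathsf D)F$. Since $\mathsf D^2=\Lambda^2$, it follows that
$$(\partial_0+\mathsf D)w=0,\qquad(\partial_0-\mathsf D)v=0 .$$

Near $x_0=0$, the equation $x_0+t\varphi=0$ defines a graph $\Sigma$ given by $x_0=\eta_t(x')=-t\varphi(0,x')+O(t^2)$. As a quaternion, its upper normal is $\nu=(1+t\bar Q)/|1+t\bar Q|$. Below, $\int_\Sigma$ is the surface integral divided by $|\mathbb T^3|$.

*The sum of the two energies.* The vector field $(\langle e_\mu w,v\rangle)_{\mu=0}^3$ is divergence free and tends to $(1,0,0,0)$ as $x_0\to-\infty$. Hence $\int_\Sigma\langle\nu w,v\rangle=1$.

Let $s=\sqrt{1+tQ}=1+\frac t2Q-\frac{t^2}8Q^2+O(t^3)$. Then $\nu s=\bar s$ exactly. At $x_0=0$ we have $Q^2-\bar Q^2=-8F$. So on $\Sigma$,
$$\nu w-v=\nu(w-s)-(v-\bar s)=t^2\big(F+\tfrac18(Q^2-\bar Q^2)\big)+O(t^3)=O(t^3).$$
Therefore
$$\int_\Sigma(|w|^2+|v|^2)=2+O(t^6). \tag{3}$$

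*The difference.* The quaternions $w$ and $\bar v$ differ only in the sign of $K$. Thus
$$|w|^2-|v|^2=t^3\,\nabla\varphi\cdot K-t^4F\cdot K.$$
The area element of $\Sigma$ is $1+O(t^2)$. Expanding in $x_0$ gives
$$\int_\Sigma(|w|^2-|v|^2)=t^3[\nabla\varphi\cdot K]-t^4\big[\varphi\nabla\Lambda\varphi\cdot K+\varphi\nabla\varphi\cdot\Lambda K+F\cdot K\big]+O(t^5).$$
Since $\operatorname{div}K=0$, we have $[\nabla\varphi\cdot K]=[\varphi\nabla\varphi\cdot\Lambda K]=0$ and $[\varphi\nabla\Lambda\varphi\cdot K]=-2\mathcal H$. Together with (3) this gives
$$\gamma=1+\tfrac12t^4\mathcal H+O(t^5).$$

*A profile with $\mathcal H<0$.* Take $\varphi=\varphi_1+\varphi_2$ with
$$\varphi_1=\cos x_1+\cos x_2,\qquad \varphi_2=\cos(x_1-x_3)-\sin(x_2+x_3).$$
Then $F=\frac{\sqrt2-1}2\varphi_2\nabla\varphi_1$ up to a gradient, which does not affect $\mathcal H$. We have $-\varphi_2\nabla\varphi_1=X_1+X_3+X_5$, where $\Lambda X_i=\sqrt i\,X_i$ and
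$$\begin{aligned}X_1&=\tfrac12(\sin x_3,\,-\cos x_3,\,0),\\ X_3&=(-\sin x_1\sin(x_2+x_3),\ \sin x_2\cos(x_1-x_3),\ 0),\\ X_5&=\tfrac12(\sin(2x_1-x_3),\ \cos(2x_2+x_3),\ 0).\end{aligned}$$
For a field $X=(X^1,X^2,0)$ one has $[X\cdot\operatorname{curl}X]=2[X^2\partial_3X^1]$. For the three fields above this equals $-\frac14$, $\frac14$ and $0$. Hence
$$\mathcal H=-\frac{(\sqrt2-1)^2}{16}\Big(1-\frac1{\sqrt3}\Big)<0 .\qquad∎$$

No such boundary exists in $\mathbb R^3$. There, if $Du=0$, the field $(u^*\sigma_ju)_j$ is divergence free and has length $|u|^2$, which forces $\gamma\ge1$.

## 4. Proof of Theorem A

Let $n\ge4$ and fix $t,\eta_t,w,\gamma$ as in Proposition 3.

Take orthonormal coordinates $x_0,\dots,x_{n-1}$, with corresponding matrices $\sigma_0,\dots,\sigma_{n-1}$. The matrices $I_j=\sigma_0^*\sigma_j$, $j\ge1$, are skew-Hermitian, anticommute and square to $-1$. Also $\sigma_0^*D=\partial_0+\sum I_j\partial_j$.

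The product $I_1I_2I_3$ is a Hermitian involution commuting with $I_1,I_2,I_3$. On $E=\ker(I_1I_2I_3+1)$, the rule $e_j\mapsto I_j$ defines an action of $\mathbb H$ with $|pu|=|p||u|$. Reversing $x_3$ if necessary, we may assume $E\ne0$. Every such action is an orthogonal sum of copies of the standard one on $\mathbb C^2$. In particular, **for $n=4$ the space $E$ is all of $\mathbb C^N$.**

**Lemma 4.** Suppose that $\Omega$ coincides with $\{x_0<0\}$ near a closed disc $\Delta\subset\{x_0=0\}$. Consider finitely many smooth functions $u:\overline\Omega\to E$, and let $\varepsilon>0$. There are a domain $\Omega'$ and corresponding smooth functions $u'$ on $\overline{\Omega'}$ such that
$$\|1_{\Omega'}u'-1_\Omega u\|_2+\|1_{\Omega'}Du'-1_\Omega Du\|_2<\varepsilon,$$
$$\int_{\partial\Omega'}|u'|^2\le\int_{\partial\Omega}|u|^2-(1-\gamma)\int_\Delta|u|^2+\varepsilon .$$
The domain $\Omega'$ arises by replacing $\Delta$ with a graph of height less than $\varepsilon$ and slope $O(t)$. Nothing changes outside a prescribed neighbourhood of $\Delta$.

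*Proof.* Extend each $u$ smoothly, with values in $E$. Choose a cutoff $\chi\in C_c^\infty(\mathbb R^n)$ supported in the given neighbourhood. We require that its restriction to $\{x_0=0\}$ is supported in the interior of $\Delta$ and equals $1$ on a slightly smaller disc $\Delta'$. Choose a cutoff $\zeta$ on $\Delta$, supported in its interior and equal to $1$ near $\Delta\cap\operatorname{supp}\chi$.

With $x'=(x_1,x_2,x_3)$ and small $\tau>0$, replace $\Delta$ by the graph $x_0=\tau\zeta\,\eta_t(x'/\tau)$. Put
$$u'=u+(w_\tau-1)\chi u,\qquad w_\tau(x)=w(x_0/\tau,x'/\tau).$$
Because $(\partial_0+\mathsf D)w=0$, the terms of order $1/\tau$ cancel:
$$Du'-Du=\sum_j\sigma_j(w_\tau-1)\partial_j(\chi u).$$
So $u'-u$ and $Du'-Du$ are $O(e^{x_0/\tau})$ pointwise on $\operatorname{supp}\chi$. Their $L^2(\Omega')$ norms are $O(\sqrt\tau)$.

By periodic averaging, the boundary integral over the graph above $\Delta'$ tends to $\gamma\int_{\Delta'}|u|^2$. The part above $\Delta\setminus\Delta'$ is at most $C|\Delta\setminus\Delta'|$ for small $\tau$, with $C$ independent of $\Delta'$. Choose first $\Delta'$ and then $\tau$. ∎

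To create flat discs, write the boundary near a point as a graph $g$ over its tangent plane. Replace $g$ by $(1-\chi(\cdot/r))g$, where now $\chi=1$ near the closed unit ball and $\chi$ is supported in the ball of radius $2$. This produces a flat disc of radius $r$. It changes the graph by $O(r^2)$ and its slope by $O(r)$.

**Proof of part 1.** The polynomials $(x_1-x_0I_1)^k\xi$ solve $Du=0$. So we can choose $u_1,\dots,u_j$, orthonormal in $L^2(\Omega)$, with $Du_i=0$. Let $S=\sum_i\int_{\partial\Omega}|u_i|^2$.

Flatten the boundary at a maximal $5r$-separated set of points. The balls of radius $5r$ around these points cover $\partial\Omega$. So as $r\to0$ the flat discs carry at least $5^{-3}S-o(1)$ of the sum, while all integrals change by $o(1)$.

Apply Lemma 4 on each disc, which is possible because $E=\mathbb C^N$. This multiplies $S$ by a factor of at most $1-(1-\gamma)/200$. The changes in the Gram matrix, in the norms $\|Du_i\|_2$ and in the volume are as small as we wish. The new domain is the image of the old one under a diffeomorphism with arbitrarily small displacement.

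The factor does not depend on the domain or on the functions, so the step can be repeated. After finitely many steps, $S$ and all $\|Du_i\|_2$ are arbitrarily small, and the Gram matrix is close to the identity. A dilation close to the identity restores the volume. By min-max, $\mu_j(\Omega',a)$ can be made arbitrarily small for any prescribed $a$. Apply Lemma 1 with $\lambda=m+\varepsilon$.

**Proof of part 2.** Only $n\ge5$ remains. Let $V$ be the prescribed volume, and let $B_L\subset\mathbb R^{n-4}$ be a large ball. Choose a real $\chi\in C_c^\infty(B_L)$ with $\|\chi\|_2=1$ and $\|\nabla\chi\|_2\le C/L$.

By part 1 there is $\omega\subset\mathbb R^4$, diffeomorphic to a ball, with volume $V/|B_L|$ and $\mu_j(\omega,a)<L^{-2}$. Embed $\mathbb C^2$ in $E$ compatibly with the action of $\mathbb H$. On $\omega\times B_L$,
$$q_a(u\chi)\le2q_a^\omega(u)+CL^{-2}\|u\|_{L^2(\omega)}^2 .$$
Round off the edge $\partial\omega\times\partial B_L$ away from $\operatorname{supp}\chi$, and dilate slightly. The result is diffeomorphic to a ball, has volume $V$, and has $\mu_j\le CL^{-2}$. Lemma 1 concludes the proof.

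**Proof of part 3.** Let $a=b(\lambda_1(B)+m)$ and $k^2=\lambda_1(B)^2-m^2$. Take $u=f\xi$ from Lemma 2, with $0\ne\xi\in E$. Then $q_a(u)-k^2\|u\|_2^2=0$ on $B$.

Flatten the sphere at $(1,0,\dots,0)$. This changes that quantity and the volume by $O(r^{n+1})$. Lemma 4 then lowers the quantity by at least $c(1-\gamma)r^{n-1}$. Restoring the volume by a dilation costs $O(r^{n+1})$.

For small $r$ the new domain therefore has $\mu_1<k^2$, and so $\lambda_1<\lambda_1(B)$. It is of the form $\Omega_\eta$ with $\|\eta\|_{C^1}=O(t+r)$. ∎

## 5. Proof of Theorem B

Identify $\mathbb C^2$ with $\mathbb H$ so that $-i\sigma_j$ is left multiplication by $e_j$. All inner products are now real. For $\Psi=(u,v)\in\mathbb H^2$ put $A_j\Psi=(e_jv,e_ju)$ and $\beta\Psi=(u,-v)$. The $A_j$ are skew-symmetric, and $H=A\cdot\nabla+m\beta$. The boundary condition is
$$\Psi\in L_\nu:=\{(u,-b\nu u):u\in\mathbb H\}.$$
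The form $\langle(A\cdot\nu)\,\cdot,\cdot\rangle$ vanishes on $L_\nu\times L_\nu$. Green's formula reads
$$\int_\Omega\langle\mathsf Dp,q\rangle-\langle p,\mathsf Dq\rangle=\int_{\partial\Omega}\langle\nu p,q\rangle. \tag{4}$$

Let $\lambda_0=\lambda_1(B)$, $a=b(\lambda_0+m)$ and $k^2=\lambda_0^2-m^2$. Right multiplication by quaternions commutes with $H$. By Lemma 2,
$$\ker(H_B-\lambda_0)=\Psi_0\mathbb H,\qquad \Psi_0=\big(f,\ \nabla f/(\lambda_0+m)\big),$$
and $\Psi_0=(1,-bx)$ on $S^2$.

Put $\Omega=\Omega_\eta$, $\delta=\|\eta\|_{C^1}$ and $\epsilon=\|\eta\|_{H^{1/2}}$. Mollifying $\eta$ at scale $1-|x|$ gives the standard linear extension $\tilde\eta$ to $B$, with $\|\tilde\eta\|_{W^{1,\infty}}\le C\delta$ and $\|\tilde\eta\|_{H^1}\le C\epsilon$. For small $\delta$, the map $\Phi(x)=(1+\tilde\eta(x))x$ is bi-Lipschitz from $B$ onto $\Omega$. The matrix $h=\nabla\Phi-I$ is linear in $\eta$ and satisfies
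$$\|h\|_\infty\le C\delta,\qquad\|h\|_2\le C\epsilon .$$

Let $\Psi$ be an eigenfunction for $\lambda=\lambda_1(\Omega)$, and put
$$s=\lambda-\lambda_0,\qquad z=\Psi\circ\Phi-\Psi_0 .$$
In this section $o(1)$ refers to $\delta\to0$. We will expand $s$ to second order with error $o(\epsilon^2)$.

### Step 1. Convergence

Lemma 1, with the ball's ground states as test functions, gives $\limsup\lambda\le\lambda_0$. Normalize $\Psi$ in $L^2$. By (2) its trace is bounded in $L^2$. By (1) the functions $1_\Omega\Psi$ are then precompact in $L^2(\mathbb R^3)$.

If $\Theta$ is smooth and satisfies the boundary condition on $S^2$, Green's formula gives $\int_\Omega\langle\Psi,(H-\lambda)\Theta\rangle=O(\delta)$. So every limit is an eigenfunction of $H_B$ with eigenvalue in $[m,\lambda_0]$. That eigenvalue must be $\lambda_0$.

After multiplying $\Psi$ on the right by a suitable quaternion, we therefore have
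$$z\perp\Psi_0\mathbb H,\qquad \|z\|_2+|s|=o(1).$$

### Step 2. The cubic term is negligible

We extend functions by zero outside $\Omega$. Derivatives are taken inside $\Omega$.

**Lemma 5.** Let $U$ be a ball of radius $r\le1$, and let $Z=(p,q)\in H^1(\Omega;\mathbb H^2)$. Suppose that
$$r|A\cdot\nabla Z|\le C_0(|Z|+\kappa)\ \text{ in }2U\cap\Omega,\qquad |q+b\nu p|\le C_0\kappa\ \text{ on }2U\cap\partial\Omega.$$
Then, with $C=C(b,C_0)$,
$$\big(\operatorname{avg}_U|Z|^3\big)^{1/3}\le CY,\qquad Y:=\big(\operatorname{avg}_{2U}|Z|^2\big)^{1/2}+\kappa .$$

*Proof.* Let $Z'=\chi Z$, where $\chi$ is a standard cutoff for $U\subset2U$. Then $\|Z'\|_2\le CYr^{3/2}$ and $\|A\cdot\nabla Z'\|_2\le CYr^{1/2}$. Formula (4) and the boundary hypothesis give $\|Z'\|_{L^2(\partial\Omega)}\le CYr$. Hölder's inequality gives $\|A\cdot\nabla Z'\|_{3/2}\le CYr$.

For $g\in C_c^\infty(\Omega)$, let $\Theta$ be the decaying solution of $A\cdot\nabla\Theta=g$ in $\mathbb R^3$. The Calderón–Zygmund, Sobolev and trace inequalities give
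$$\|\nabla\Theta\|_{3/2}+\|\Theta\|_3+\|\Theta\|_{L^2(\partial\Omega)}\le C\|g\|_{3/2}.$$
By Green's formula, $|\int\langle Z',g\rangle|\le CYr\|g\|_{3/2}$. Hence $\|Z'\|_3\le CYr$. ∎

We combine this with a stopping-time argument, as in Gehring's lemma. Let $\kappa\ge100\|Z\|_2$. Around almost every point of $\{|Z|>\kappa\}$ there is a largest ball on which the average of $|Z|^2$ equals $\kappa^2$. Its radius is less than $1/10$. By Vitali's lemma there are balls $V_i$, of radii $r_i\le1$, that cover $\{|Z|>\kappa\}$ up to a null set and satisfy
$$\operatorname{avg}_{2V_i}|Z|^2\le\kappa^2,\qquad\sum_i\kappa^2r_i^3\le C\|Z\|_2^2. \tag{5}$$

Now let $Z=(p,q)=z\circ\Phi^{-1}$. It satisfies
$$A\cdot\nabla Z=(\lambda-m\beta)Z+O(\delta+|s|)\ \text{ in }\Omega,\qquad q+b\nu p=O(\delta)\ \text{ on }\partial\Omega. \tag{6}$$
Take $\kappa=\delta+|s|+100\|Z\|_2$. Lemma 5 gives $\int_{V_i}|Z|^3\le C\kappa^3r_i^3$. Summing over $i$ and adding the region $\{|Z|\le\kappa\}$, we obtain
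$$\|z\|_3^3\le C\kappa\|z\|_2^2=o(1)\|z\|_2^2. \tag{7}$$

### Step 3. An identity without boundary terms

For $p\in\operatorname{Im}\mathbb H$ define
$$R_p(u,v)=(up,\,vp),\qquad R'_p(u,v)=(vp/b,\,-b\,up).$$
Let $\mathfrak g$ be the real span of these maps. Direct substitution shows that every $R\in\mathfrak g$ has two properties:
$$RL_\nu\subset L_\nu\ \text{ for every unit vector }\nu,\qquad A_jR=-R^{T}A_j .$$
The second says that $A_jR$ is symmetric. By the first, for any field $R\in H^1(\Omega;\mathfrak g)$, the current $(\langle\Psi,A_jR\Psi\rangle)_j$ has zero normal component on $\partial\Omega$.

Integrate its divergence, and add the weak equation tested with $\Xi\in H^1_0$. This gives
$$\int_\Omega\tfrac12\sum_j\langle\Psi,A_j(\partial_jR)\Psi\rangle-\langle(\lambda-m\beta)\Psi,R\Psi\rangle+\langle\Psi,(H-\lambda)\Xi\rangle=0. \tag{8}$$
The normal $\nu$ does not appear in (8).

On the ball we have $-R^T(\lambda_0-m\beta)\Psi_0=\sum_jA_jR\,\partial_j\Psi_0$. Therefore the derivative of the left side of (8) with respect to $\Psi$, at $\Psi_0$ and in the direction $z$, is
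$$\int_B\langle z,(H-\lambda_0)(R\Psi_0+\Xi)\rangle .$$

Every $\Theta=(\theta,\theta')\in\operatorname{dom}H_B$ has the form $R\Psi_0+\Xi$. Indeed, take
$$R=R_{\operatorname{Im}\theta}+(\operatorname{Re}\theta)R'_x,\qquad\Xi=\Theta-R\Psi_0. \tag{9}$$
On $S^2$, both $\Theta$ and $R\Psi_0$ lie in $L_x$ and have first component $\theta$. So $\Xi\in H_0^1$.

Insert $R\circ\Phi^{-1}$ and $\Xi\circ\Phi^{-1}$ in (8) and change variables. This introduces only the determinant and the cofactors of $I+h$. The integrand is thus a polynomial in $(z,h,s)$, of degree at most two in $z$. Its constant term integrates to zero, by (8) on the ball. With $J\Theta=(\Theta,\nabla\Theta)$ we obtain
$$\int_B\langle z,(H_B-\lambda_0)\Theta\rangle-s\int_B\langle\Psi_0,\Theta\rangle=\int_B\big(P_1(h)+P_2(z,h,s)+P_3\big)\cdot J\Theta. \tag{10}$$
Here $P_1$ is linear and $P_2$ is quadratic, both with fixed bounded coefficients, and
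$$|P_3|\le C(|h|+|s|)(|z|^2+|h|^2+s^2).$$

### Step 4. The expansion

The boundary problem for $H_B$ satisfies the Shapiro–Lopatinskii condition: by (4), a decaying half-space solution has zero trace. Let $G$ be the inverse of $H_B-\lambda_0$ on $(\Psi_0\mathbb H)^\perp$, extended by zero on $\Psi_0\mathbb H$. By elliptic regularity [ADN], $G:L^p\to W^{1,p}$ is bounded for $1<p<\infty$.

Define $z_1$, which is linear in $\eta$, by
$$\int_B\langle z_1,g\rangle=\int_BP_1(h)\cdot JGg\quad\text{for all }g.$$
Then $\|z_1\|_p\le C\|h\|_p$ for $p=2,3$. Take $\Theta=G(z-z_1)$ in (10) and use (7):
$$\|z-z_1\|_2^2\le C(\|z\|_3+\|h\|_3+|s|)^3=o(1)\,(\|z\|_2^2+\epsilon^2+s^2).$$
Taking $\Theta=\Psi_0$ gives $|s|\le C\epsilon+C(\|z\|_2^2+s^2)$. These two estimates and Step 1 yield
$$\|z\|_2+|s|\le C\epsilon,\qquad\|z-z_1\|_2=o(\epsilon).$$

Return to (10) with $\Theta=\Psi_0$, for which the first term vanishes. It first shows that $s=S_1(\eta)+O(\epsilon^2)$ with $S_1$ linear. Replacing $(z,s)$ by $(z_1,S_1)$ in $P_2$ then gives
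$$s=S_1(\eta)+S_2(\eta)+o(\epsilon^2), \tag{11}$$
where $S_1$ and $S_2$ are bounded linear and quadratic forms on $H^{1/2}(S^2)$.

These forms are the Taylor coefficients of $t\mapsto\lambda_1(\Omega_{t\eta})$, so they are rotation invariant. In particular $S_1$ is a multiple of $\int\eta$. Choose $\Pi\in\mathbb R$ so that $\mathcal F(\eta)=\lambda_1(\Omega_\eta)+\Pi|\Omega_\eta|$ has no linear term. By Schur's lemma,
$$\mathcal F(\eta)-\mathcal F(0)=\sum_{\ell\ge0}c_\ell\|\eta_\ell\|_2^2+o(\epsilon^2), \tag{12}$$
where $\eta_\ell$ is the component of degree $\ell$. Translation invariance gives $c_1=0$.

### Step 5. The coefficients

We claim that
$$(\lambda_0+m)\|\Psi_0\|_2^2\;c_\ell\ \ge\ (\ell-1)\Big(\frac a2+\frac{a^2}5\Big)\qquad(\ell\ge2). \tag{13}$$

For $\ell\ge1$ write
$$a_\ell=a_\ell(k),\quad d_\ell=a-a_\ell>0,\quad p_\ell=\ell+d_\ell,\quad L=\ell(\ell+1).$$
The Bessel recurrence reads $k^2=a_\ell(2\ell+3-a_{\ell+1})$. For $\ell=0$ it gives $k^2=a(3-a_1)$.

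Let $\eta$ be a real spherical harmonic of degree $\ell\ge1$ and norm one. On $\partial\Omega_{t\eta}$ put $\mathcal B=a-\nu\mathsf D$. Since $f'(1)=-a$ and $f''(1)=2a-k^2$, we have $(af+f')'(1)=-ap_1$. Also $\mathcal L\eta=x\times\nabla\eta$. Hence
$$\mathcal Bf=af+\partial_\nu f-\nu\times\nabla f=ta(\mathcal L-p_1)\eta+O(t^2),$$
$$\int_{\partial\Omega_{t\eta}}\langle\mathcal Bf,f\rangle=t^2\big(C_*+\tfrac a2L\big)+O(t^3).$$
Here $C_*=\frac12\big(r^2f(af+f')\big)''(1)$ does not depend on $\ell$.

Let $u_1$ be the entire solution of $-\Delta u_1=k^2u_1$ of degree $\ell$ whose values on $S^2$ are $-a(p_\ell-\mathcal L)^{-1}(\mathcal L-p_1)\eta$. Then $\tilde u=f+tu_1$ satisfies $\mathcal B\tilde u=O(t^2)$. Put $\tilde\Psi=(\tilde u,\mathsf D\tilde u/(\lambda_0+m))$.

By Step 1, (4) and (6), the first component $u$ of $\Psi$ satisfies $\|u-f\|_{L^2(\partial\Omega_{t\eta})}\to0$. Two uses of Green's formula give
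$$(\lambda_0+m)\,s\int\langle\Psi,\tilde\Psi\rangle=\int_{\partial\Omega_{t\eta}}\langle u,\mathcal B\tilde u\rangle=\int_{\partial\Omega_{t\eta}}\langle f,\mathcal B\tilde u\rangle+o(t^2)=\int_{\partial\Omega_{t\eta}}\langle\mathcal Bf,\tilde u\rangle+o(t^2).$$

Abbreviate $p=p_\ell$, $d=d_\ell$, $y=p-p_1$ and $T=p(p+1)-L=d(2\ell+1+d)$. We have $(p-\mathcal L)^{-1}=(p+1+\mathcal L)/T$ and $\langle\eta,\mathcal L\eta\rangle=0$. Therefore
$$\int_{S^2}\big\langle(\mathcal L-p_1)\eta,(p-\mathcal L)^{-1}(\mathcal L-p_1)\eta\big\rangle=p_1+\frac yT\big(L-p_1(p+1)\big).$$
The second-order change of volume does not depend on $\ell$. Subtracting the case $\ell=1$ gives
$$(\lambda_0+m)\|\Psi_0\|_2^2\,c_\ell=a\Big\{\frac{L-2}2+\frac{ay}T\big(p_1(p+1)-L\big)\Big\}. \tag{14}$$

The recurrence and $a_{\ell+1}\le a_1$ give
$$\frac{a_\ell}a\le\frac{3-a_1}{2\ell+3-a_1}.$$
In particular $a_1\le\frac35a$. So $e:=a_1-a_\ell$ satisfies $0\le e\le\min(a_1,\frac35d)$, and $y=\ell-1+e$. Using $(3-e)(e-1)\le e$, we get for $\ell\ge2$
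$$\frac{2ay}d\le\frac{(2\ell+3-e)(\ell-1+e)}\ell=2\ell+1+e+\frac{(3-e)(e-1)}\ell\le2\ell+1+d .$$
Thus $ay/T\le\frac12$. Moreover,
$$p_1(p+1)-L\ge d_1(\ell+1+d)-(\ell^2-1),\qquad \frac{ay}T\,d_1(\ell+1+d)\ge\frac{yd_1}2\ge\frac{(\ell-1)a}5 .$$
Inserting these three bounds in (14) proves (13).

Finally, the volume and barycentre conditions give $\|\eta_0\|_2+\|\eta_1\|_2\le C\|\eta\|_2^2$. So (12) and (13) imply $s\ge c\,\epsilon^2$ for small $\delta$. ∎

## 6. Proof of Theorem C

Scale to $R=1$. By Lemma 1, the claim is equivalent to $\mu_1(\Omega,a)>\mu_1(B,a)$ for non-balls, where $a=b(\lambda_1(B)+m)=a_0(k)$. We have $a_0(k)/k\ge b(1+m/\pi)$. So $a\to\infty$ when $b(1+m)\to\infty$.

Suppose the theorem is false. Then there are a sequence $a\to\infty$ and convex non-balls $\Omega$, with volume $|B|$ and barycentre $0$, such that $\mu_1(\Omega,a)\le\mu_1(B,a)$. Put $\lambda=\mu_1(\Omega,a)^{1/2}$, and **redefine** $m=0$ and $b=a/\lambda$. By Lemma 1,
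$$\lambda=\lambda_1(\Omega)\le\lambda_0=\lambda_1(B)<\pi,\qquad b\lambda\to\infty .$$
We show that (12) holds along this sequence. From now on all constants are independent of $b$.

### Step 1. Pointwise bounds and convergence

We use an identity from [ALR]. For the MIT operator $H'$, with boundary parameter $1$ and mass $m'$, and for $\psi$ in its domain,
$$\|H'\psi\|_2^2=\|\nabla\psi\|_2^2+m'^2\|\psi\|_2^2+\int_{\partial\Omega}\big(m'+\tfrac12\operatorname{div}_{\partial\Omega}\nu\big)|\psi|^2. \tag{15}$$
The curvature term is nonnegative on convex domains.

Let $\Psi=(u,v)$ be our eigenfunction. Then $\psi=(u,v/b)$ is an MIT eigenfunction with mass $m'=\lambda(b-1/b)/2\to\infty$ and eigenvalue $(m'^2+\lambda^2)^{1/2}$. Polarize (15), test with $\varphi\psi/(|\psi|^2+\tau^2)^{1/2}$, and let $\tau\to0$. This gives
$$\int_\Omega\nabla|\psi|\cdot\nabla\varphi+m'\int_{\partial\Omega}|\psi|\varphi\le\lambda^2\int_\Omega|\psi|\varphi\qquad(\varphi\ge0).$$

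Normalize $\|\psi\|_\infty=1$. Suppose $\Omega$ lies in a slab $\{0<l<w\}$, where $l$ is affine and $|\nabla l|=1$. The comparison principle for the Robin problem gives
$$|\psi|\le\pi^2\Big(\frac{l(w-l)}2+\frac w{2m'}\Big).$$
So the minimal width of $\Omega$ is bounded below. By convexity and the volume constraint, its diameter is bounded above. With $d=\operatorname{dist}(\cdot,\partial\Omega)$, the same estimate now gives
$$|\psi|\le C(d+1/m').$$

In particular $|\psi|$ attains its maximum at distance at least $c>0$ from the boundary. There $v/b=\mathsf Du/(b\lambda)\to0$, by interior estimates. Along a subsequence, $\Omega$ converges to a convex domain and $u$ converges locally smoothly to some $u_\infty\ne0$ with $|u_\infty|\le Cd$. This limit is a Dirichlet eigenfunction with eigenvalue at most $\pi^2$.

By the classical Faber–Krahn theorem, the limit domain is $B$ and $\lambda\to\pi$. By convexity, $\Omega=\Omega_\eta$ with $\delta\to0$. Since $m'$ is now comparable to $b$,
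$$|u|\le C(d+1/b),\qquad|v|\le C.$$
The second bound follows from $|v|\le b|\psi|$ where $d\le1/b$, and from interior gradient estimates for $u$ elsewhere.

We use the notation of Section 5, except that we divide $\Psi_0$ by $b$. Then $\Psi_0=(1/b,-x)$ on $S^2$, and $\Psi_0$ converges smoothly to a nonzero limit. Put $\varrho=1-|x|+1/b$ on $B$ and transport it to $\Omega$ by $\Phi$. There it is $2$-Lipschitz and comparable to $d+1/b$.

For a pair $Z=(p,q)$ write $\hat Z=(p/\varrho,q)$. After a right multiplication of $\Psi$, the bounds above and dominated convergence give
$$z\perp\Psi_0\mathbb H,\qquad\|\hat z\|_\infty\le C,\qquad\|\hat z\|_2+|s|\to0 .$$

### Step 2. A Hardy inequality

On both $\Omega$ and $B$,
$$\|p/\varrho\|_2^2\le C\,q_b(p). \tag{16}$$
To prove this, let $W=1_\Omega p$. Combine (1) with the trace inequality $\|\varphi\|_{L^2(\partial\Omega)}^2\le C(b\|\varphi\|_2^2+b^{-1}\|\nabla\varphi\|_2^2)$. By duality, the Fourier transform of $W$, multiplied by $\min(|\xi|,b)$, has $L^2$ norm at most $Cq_b(p)^{1/2}$.

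Hence the mollification $W_1$ of $W$ at scale $1/b$ satisfies
$$\|\nabla W_1\|_2+b\|W-W_1\|_2\le Cq_b(p)^{1/2}.$$
Apply the classical Hardy inequality to $W_1$ on the convex set $\Omega+B_{1/b}$. Use $\varrho\ge1/b$ for $W-W_1$. This proves (16).

### Step 3. A substitute for (7)

We claim that
$$\|\hat z\|_4^4=o(1)\|\hat z\|_2^2. \tag{17}$$
Let $Z=(p,q)=z\circ\Phi^{-1}$. With the new normalization, (6) holds with uniform constants. Put $\kappa=\delta+|s|+100\|\hat Z\|_2$ and take the balls (5) for $\hat Z$. Let $V$ be one of them, with radius $r$, and fix $0<\tau<1/2$.

*The region $\varrho<\tau r$.* For a Lipschitz cutoff $\chi$, apply (4) to $(\chi^2p,q)$ and use (6). This bounds $\int\chi^2|q|^2+b\int_{\partial\Omega}\chi^2|p|^2$ by the right side of the next display. Applying (16) to $\chi p$ then gives
$$\int\chi^2|\hat Z|^2\le C\int(|\nabla\chi|^2+\chi^2)|p|^2+C\kappa^2\Big(\int_\Omega\chi^2+\frac1b\int_{\partial\Omega}\chi^2\Big).$$

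If $V$ meets the region, then $1/b\le\varrho\le Cr$ on $2V\cap\Omega$. Take $\chi=\chi_V\,(1+\log_+(r/\varrho))$, where $\chi_V$ is a standard cutoff for $V\subset2V$. Then $|\nabla\chi|+\chi\le C/\varrho$, and the last bracket is at most $Cr^3$. By (5),
$$\int_{V\cap\{\varrho<\tau r\}}|\hat Z|^2\le\frac{C\kappa^2r^3}{\log^2\tau}.$$

*The region $\varrho\ge\tau r$.* Cover its intersection with $V$ by at most $C_\tau$ balls $U$ of radius $\tau r/10$ centred in it. On $2U\cap\Omega$, the weight $\varrho$ is comparable to its infimum $\varrho_0$. If $2U$ meets the boundary, then $\varrho_0=1/b$. So Lemma 5, with boundary parameter $1$, applies to $(p/\varrho_0,q)$. It gives
$$\int_{V\cap\{\varrho\ge\tau r\}}|\hat Z|^3\le C_\tau\kappa^3r^3.$$

Since $\hat Z$ is bounded, summing over the balls gives
$$\|\hat Z\|_4^4\le\big(\kappa^2+C/\log^2\tau+C_\tau\kappa\big)\|\hat Z\|_2^2.$$
Let $\kappa\to0$ and then $\tau\to0$. This proves (17).

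### Step 4. A uniform resolvent bound on the ball

For $\Theta=(\theta,\theta')$ and $g=(g_1,g_2)$ put
$$\hat J\Theta=(\theta/\varrho,\ \nabla\theta,\ \theta',\ \varrho\nabla\theta'),\qquad\|g\|_*=\|\varrho g_1\|_2+\|g_2\|_2 .$$
We claim that, for large $b$,
$$\|\hat JGg\|_2\le C\|g\|_*. \tag{18}$$

Since $\hat\Psi_0$ is bounded, the projection onto $\Psi_0\mathbb H$ is uniformly bounded in $\|\cdot\|_*$. So we may assume $g\perp\Psi_0\mathbb H$. Then $\Theta=Gg$ satisfies $\mathsf D\theta'=\lambda_0\theta+g_1$ and $\mathsf D\theta=\lambda_0\theta'+g_2$. By (4),
$$q_{b\lambda_0}(\theta)=\lambda_0^2\|\theta\|_2^2+\int_B\lambda_0\langle g_1,\theta\rangle+\langle g_2,\mathsf D\theta\rangle .$$
With (16), this bounds $q_b(\theta)^{1/2}$, $\|\theta/\varrho\|_2$ and $\|\theta'\|_2$ by $C(\|g\|_*+\|\theta\|_2)$.

For the gradients, cover $B$ by balls $U$ of radius $\varrho/10$, with $\varrho$ evaluated at the centre, whose doubles have bounded overlap. With $\varrho_0$ as in Step 3, the function $\chi_U\,(\theta/\varrho_0,\theta')$ satisfies the MIT condition. Apply (15) with $m'=0$, multiply by $\varrho_0^2$ and sum. This gives
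$$\|\hat J\Theta\|_2\le C(\|g\|_*+\|\theta\|_2).$$

If (18) failed, there would be a sequence with $b\to\infty$, $\|\theta\|_2=1$ and $\|g\|_*\to0$. Then $\theta$ would subconverge in $L^2$ to a first Dirichlet eigenfunction of $B$. So $\Theta$ would converge weakly to a nonzero right multiple of $\lim\Psi_0$. This contradicts $\Theta\perp\Psi_0\mathbb H$.

### Step 5. Conclusion

Let $\chi_b$ equal $1$ on $S^2$, be supported in $\{\varrho\le2/b\}$, and satisfy $|\nabla\chi_b|\le Cb$. Replace (9) by
$$R=b\chi_b\big(R_{\operatorname{Im}\theta}+(\operatorname{Re}\theta)R'_x\big),\qquad\Xi=\Theta-R\Psi_0\in H^1_0 .$$
Write $R=R_p+R'_{p'}$. The following pointwise bounds are immediate from the definitions:

* $|p|+|p'|+\varrho|\nabla p|+\varrho|\nabla p'|+|\hat J\Xi|\le C|\hat J\Theta|$;
* $|\widehat{R_pZ}|+|\widehat{R'_pZ}|\le C|p||\hat Z|$ on $\{\varrho\le2/b\}$, for all $p$ and $Z$;
* $|\langle Z,A_jZ'\rangle|\le\varrho|\hat Z||\hat Z'|$ for all $Z$ and $Z'$.

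They show that the right side of (10) can be written with $\hat z$ and $\hat J\Theta$ in place of $z$ and $J\Theta$, with coefficients bounded independently of $b$.

Define $z_1$ as before. Take $\Theta=Gg$ with arbitrary $g$. By (18) and duality, $\|\hat z_1\|_2\le C\epsilon$. Using also (17),
$$\|\hat z-\hat z_1\|_2\le C(\|\hat z\|_4^2+\|h\|_4^2+s^2)=o(1)\,(\|\hat z\|_2+\epsilon+|s|).$$
Since $\hat J\Psi_0$ is bounded, the choice $\Theta=\Psi_0$ now yields (11) exactly as in Section 5, with uniformly bounded forms $S_1$ and $S_2$. They are the same Taylor coefficients as before, because for fixed $b$ the argument of Section 5 also works with this choice of $R$.

Thus (12) holds along the sequence, with $c_0$ bounded. In (13), which refers to the ball and the original normalization, $a=b\lambda_0$ and $\|\Psi_0\|_2^2\le Cb^2$. Hence $c_\ell\ge c(\ell-1)$ for $\ell\ge2$, uniformly in $b$.

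The volume and barycentre conditions then give $s\ge c\,\epsilon^2$ far along the sequence. Since $\Omega$ is not a ball, $\epsilon>0$. This contradicts $s\le0$. ∎
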